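\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Gonality of modular curves modulo $p$]{A nearly uniform gonality bound for modular curves modulo $p$}
\author{Claude}
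\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14G35; Secondary 14H51, 11G18, 14G17}
\keywords{gonality, modular curve, supersingular point, Wronskian, uniform boundedness}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p$, and let $X$ be a modular curve over $k$ of degree $\mu$ over the $j$-line. We show that every non-constant rational function on $X$ has degree at least $\mu/(60\log_2 p)$. Thus Abramovich's linear gonality bound for complex modular curves holds in every characteristic, as predicted by Poonen, up to a factor of $\log p$. For level prime to $p$ and linear series of dimension at least $p^{\varepsilon}$, we obtain a linear bound whose constant does not depend on $p$. As an application, we bound Galois images, isogenies and torsion of non-isotrivial elliptic curves over function fields in terms of the gonality and $\log p$.
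\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

The gonality $\gon(X)$ of a smooth projective curve $X$ over an algebraically closed field is the least degree of a non-constant rational function on $X$. If $X$ is the complex modular curve attached to a congruence subgroup of index $\mu$ in $\operatorname{PSL}_2(\Z)$, then the function $j$ shows that $\gon(X)\leqslant \mu$. Abramovich~\cite{Abr96} proved that this is the correct order of magnitude:
\[ \gon(X)\geqslant \frac{7}{800}\,\mu . \]
His proof uses the spectral gap of the hyperbolic Laplacian. It says nothing about the reductions of $X$ modulo primes, since gonality can drop under specialization.

From now on, $k$ is an algebraically closed field of characteristic $p>0$. Let $N\geqslant 3$ be prime to $p$, let $e\geqslant 0$, and fix a primitive $N$-th root of unity $\zeta_N\in k$. Denote by $X(p^e;N)$ the smooth projective curve over $k$ whose general point classifies an elliptic curve $E$, a basis of $E[N]$ with Weil pairing $\zeta_N$, and a generator of the kernel of the Verschiebung $E^{(p^e)}\to E$. The map $j\colon X(p^e;N)\to\PP^1$ is Galois with group
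\[ \cG(p^e;N)=\bigl((\Z/p^e\Z)^\times\times \SL_2(\Z/N\Z)\bigr)/\{\pm1\}. \]
Following Poonen~\cite{Poo07}, we call any quotient $X=X(p^e;N)/G$ by a subgroup $G$ of $\cG(p^e;N)$ a \emph{modular curve}. Its \emph{index} is $\mu(X)=[\cG(p^e;N):G]$. If we can take $e=0$, we say that $X$ has \emph{level prime to $p$}. The curves $X_0(N)$, $X_1(N)$ and $X(N)$ for $p\nmid N$ are modular curves, and so are the Igusa curves.

\begin{question}[{\cite[\S1]{Poo07}}]\label{q:poonen}
Is there a constant $c>0$, independent of $p$, such that $\gon(X)\geqslant c\,\mu(X)$ for every modular curve $X$ in characteristic $p$?
\end{question}

Poonen expected the answer to be yes. Our main result gives this inequality up to a logarithm.

\begin{theorem}\label{thm:main}
Every modular curve $X$ over an algebraically closed field of characteristic $p$ satisfies
\[ \gon(X)\geqslant \frac{\mu(X)}{60\,\lfloor\log_2 p\rfloor}. \]
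\end{theorem}

The constant $60$ cannot be lowered in this statement: the rational curve $X(5)$ has index $60$, so equality holds for it when $p=2$ or $3$. If $X$ has level prime to $p$ and genus $g$, then $g-1\leqslant\mu(X)/12$, and the theorem gives $\gon(X)\geqslant (g-1)/(5\log_2p)$.

Poonen~\cite{Poo07} proved that the gonality tends to infinity in any sequence of distinct modular curves with $p$ fixed. For level prime to $p$ he counted supersingular points, as Ogg~\cite{Ogg74} had done, and found that functions \emph{defined over $\F_{p^2}$} have degree at least $(p-1)\mu(X)/(12(p^2+1))$. His bound for $\gon(X)$ is the square root of this number, and so has order $\sqrt{\mu(X)/p}$. Schweizer~\cite{Sch05} obtained linear bounds for Igusa curves. Cadoret and Tamagawa~\cite{CT16} studied the growth of gonality for more general families of covers, and Derickx and Najman~\cite{DN23} determined the hyperelliptic and trigonal reductions of the curves between $X_0(N)$ and $X_1(N)$. For Drinfeld modular curves in generic characteristic, a linear bound is due to Cornelissen, Kato and Kool~\cite{CKK15}.

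The main point of Theorem~\ref{thm:main} is its dependence on $p$. A count of supersingular points necessarily loses a factor of order $p$; see Remark~\ref{rem:GS}. To reduce this loss to $\log p$, we start with a function $f$ of small degree and form products of its translates $f(\tau),f(2\tau),f(4\tau),\ldots$ on a modular curve of higher level. Each new factor doubles the number of independent products, while adding only a fixed amount to the ratio of degree to index. After $\lfloor\log_2p\rfloor$ steps there are enough products to apply the method of St\"ohr and Voloch~\cite{SV86}.

Theorem~\ref{thm:main} gives the following quantitative form of Poonen's uniform boundedness theorem~\cite[\S1]{Poo07}. If $E$ is a non-isotrivial elliptic curve over the function field $K$ of a curve over $k$, then the action of $\Gal(K^{\rm sep}/K)$ on the Tate modules of $E$ defines a homomorphism
\[ \rho_E\colon \Gal(K^{\rm sep}/K)\to \Z_p^\times\times\prod_{\ell\neq p}\SL_2(\Z_\ell). \]

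\begin{theorem}\label{thm:torsion}
Let $C$ be a curve of gonality $\gamma$ over $k$, let $E$ be an elliptic curve over $K=k(C)$ with $j(E)\notin k$, and let $N$ be a positive integer prime to $p$.

\smallskip
(a) The image of $\rho_E$ has index at most $120\,\gamma\log_2p$.

\smallskip
(b) If $E$ has a cyclic isogeny of degree $N$ over $K$, then $N\leqslant 60\,\gamma\log_2p$.

\smallskip
(c) If $E(K)$ has a point of order $N$, then $N\leqslant 15\sqrt{\gamma\log_2p}$.
\end{theorem}

The universal curves over $X_1(N)$ show that the exponents of $\gamma$ in (a) and (c) are optimal.

We do not know how to remove the factor $\log p$ from Theorem~\ref{thm:main}, so Question~\ref{q:poonen} in its exact form remains open. The factor does disappear, for level prime to $p$, if pencils are replaced by linear series of dimension at least $p^\varepsilon$; see Theorem~\ref{thm:series}.

In Section~\ref{sect:strategy} we set up notation, prove a weaker bound by counting points, and state the key inequality, Proposition~\ref{prop:key}. Section~\ref{sect:SV} contains the version of the St\"ohr--Voloch bound that we need, and Section~\ref{sect:key} uses it to prove Proposition~\ref{prop:key}. Theorems~\ref{thm:main} and~\ref{thm:torsion} are proved in Sections~\ref{sect:conclusion} and~\ref{sect:torsion}, respectively. Linear series of higher dimension are treated in Section~\ref{sect:series}.

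\section{Proof strategy for Theorem~\ref{thm:main} in the case of level prime to $p$}\label{sect:strategy}

Let $N\geqslant3$ be prime to $p$. We write $X(N)$ for the curve with $e=0$, $F_N$ for its function field, $g_N$ for its genus, and $\mu_N=|\SL_2(\Z/N\Z)|/2$ for its index. For a divisor $B$ on a curve, $L(B)$ denotes the Riemann--Roch space. We use the following standard facts; see~\cite{KM85}.

\smallskip
\begin{itemize}
\item The complement $Y(N)$ of the cusps in $X(N)$ is a fine moduli space for triples $(E,P,Q)$, where $P,Q$ is a basis of $E[N]$ with $e_N(P,Q)=\zeta_N$. We have $2g_N-2=\mu_N/6-\mu_N/N$, and hence
\begin{equation}\label{e:genus}
g_N-1\leqslant \mu_N/12 .
\end{equation}

\item By the Eichler--Deuring mass formula, the set $S_N$ of supersingular points of $Y(N)$ has cardinality
\begin{equation}\label{e:mass}
|S_N|=(p-1)\mu_N/12 .
\end{equation}

\item The Tate curve $\mathbb{G}_m/t^{N\Z}$ with the basis $(\zeta_N,t)$ is a $k((t))$-point of $Y(N)$; we choose the sign of the Weil pairing accordingly. This point gives an embedding $F_N\hookrightarrow k((t))$, written $f\mapsto f(t)$, under which $j$ has order $-N$.
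\end{itemize}

\smallskip
The next lemma describes the familiar twist of Frobenius which fixes all supersingular points.

\begin{lemma}\label{lem:frob}
There is a $k$-morphism $\Phi\colon X(N)\to X(N)$ of degree $p^2$ which fixes every point of $S_N$ and satisfies $h\circ\Phi\in F_N^{\,p}$ for all $h\in F_N$.
\end{lemma}

\begin{proof}
Choose an integer $\lambda$ with $\lambda p\equiv1\pmod N$. For a family $(E,P,Q)$ over a $k$-scheme, let $\psi\colon E\to E^{(p^2)}$ be the relative Frobenius isogeny of degree $p^2$, and set
\[ \Phi(E,P,Q)=\bigl(E^{(p^2)},\ \lambda\psi(P),\ \lambda\psi(Q)\bigr). \]
The new basis has Weil pairing $\zeta_N^{\lambda^2p^2}=\zeta_N$. So $\Phi$ is a morphism $Y(N)\to Y(N)$, and it extends to $X(N)$. Since $j\circ\Phi=j^{p^2}$, the degree of $\Phi$ is $p^2$. Since $j$ is a separating element of $F_N$ and $d(j\circ\Phi)=0$, we have $d(h\circ\Phi)=0$ for every $h\in F_N$; that is, $h\circ\Phi$ is a $p$-th power.

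If $E$ is supersingular, then $\ker\psi=E[p]$. Hence $\psi=\iota\circ[p]$ for an isomorphism $\iota\colon E\to E^{(p^2)}$. This isomorphism sends $P$ to $\lambda\psi(P)$ and $Q$ to $\lambda\psi(Q)$, so $\Phi$ fixes $(E,P,Q)$.
\end{proof}

As a warm-up, we observe that the count of Ogg and Poonen can be phrased in terms of $\Phi$, and then does not involve a field of definition.

\begin{proposition}\label{prop:warmup}
Every non-constant $f\in F_N$ has degree at least $\dfrac{p-1}{12(p^2+1)}\,\mu_N$.
\end{proposition}

\begin{proof}
After a fractional linear substitution, we may assume that $f$ has no poles in $S_N$. The functions $f\circ\Phi$ and $f$ have different degrees, so $f\circ\Phi-f$ is non-zero. It has degree at most $(p^2+1)\deg f$ and vanishes on $S_N$. Now apply~\eqref{e:mass}.
\end{proof}

\begin{remark}\label{rem:GS}
No argument using only the genus and the number of $\F_{p^2}$-points can improve the order of magnitude $1/p$ in Proposition~\ref{prop:warmup}. Indeed, for even $i$, the $i$-th curve in the tower of Garcia and Stichtenoth~\cite{GS96} over $\F_{p^2}$ has genus $(p^{i/2}-1)^2$ and at least $(p-1)p^i$ rational points. Nevertheless it carries a function of degree $p^{i-1}$.
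\end{remark}

To do better, we will replace $f\circ\Phi-f$ by a determinant built from $n+1$ functions, which vanishes to order $n$ at each supersingular point. We would like $n$ to be about $p/2$. The determinant is non-zero provided that the functions are linearly independent over the subfield of $p$-th powers, so we need a way to detect such independence.

Let $\Lambda=k((t^p))$. For a $k$-subspace $V\subset F_N$, let $\Lambda V$ be the $\Lambda$-span of $V$ in $k((t))$, and define the \emph{set of exponents} of $V$ to be
\[ \cE(V)=\{\ord_t(w) \bmod p \;:\; 0\neq w\in\Lambda V\}\subset\F_p . \]

\begin{lemma}\label{lem:exponents}
The cardinality of $\cE(V)$ is the dimension of the $F_N^{\,p}$-span of $V$.
\end{lemma}

\begin{proof}
Series whose orders are distinct modulo $p$ are linearly independent over $\Lambda$. Hence $|\cE(V)|\leqslant\dim_\Lambda\Lambda V$. On the other hand, $k((t))=\bigoplus_{i=0}^{p-1}t^i\Lambda$, and a non-zero series whose order is congruent to $i$ has non-zero $i$-th component. So the projection of $\Lambda V$ to the components indexed by $\cE(V)$ is injective. Therefore $|\cE(V)|=\dim_\Lambda\Lambda V$.

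The elements $1,j,\ldots,j^{p-1}$ form a basis of $F_N$ over $F_N^{\,p}$. Their orders are distinct modulo $p$, so they remain independent over $\Lambda$. Thus $F_N$ and $\Lambda$ are linearly disjoint over $F_N^{\,p}$, and the lemma follows.
\end{proof}

Our key inequality turns the growth of sums of dilates of $\cE(V)$ into a lower bound for degrees.

\begin{proposition}\label{prop:key}
Let $B$ be a divisor on $X(N)$, let $V\subset L(B)$ be a subspace, and set $\cE=\cE(V)$. Let $u_1,\ldots,u_m$ be positive integers prime to $p$, and let $n$ be an integer with
\[ 1\leqslant n<|u_1\cE+\cdots+u_m\cE| . \]
Then
\[ m\deg B\geqslant \frac{n(p-n)}{p^2+n}\cdot\frac{\mu_N}{12}. \]
\end{proposition}

The case $m=n=1$ recovers Proposition~\ref{prop:warmup}. For Theorem~\ref{thm:main} we will take $u_i=2^{i-1}$.

\section{A St\"ohr--Voloch inequality}\label{sect:SV}

The lemma below is the bound of St\"ohr and Voloch~\cite{SV86} for a classical linear series, stated so that the series need not be defined over a finite field. The differentiation argument showing that the determinant is non-zero is also known; cf.~\cite{SV86,HV90}. We give the complete proof.

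\begin{lemma}\label{lem:SV}
Let $Y$ be a smooth projective curve of genus $g$ over $k$, with function field $F$. Let $\Phi\colon Y\to Y$ be a morphism of degree $q\geqslant1$ such that $h\circ\Phi\in F^p$ for all $h\in F$, and let $S$ be a finite set of fixed points of $\Phi$. Suppose that $A$ is a divisor on $Y$, that $n\geqslant1$, and that $v_0,\ldots,v_n\in L(A)$ are linearly independent over $F^p$. Then
\[ n\,|S|\leqslant (q+n)\deg A+n(n-1)(g-1). \]
\end{lemma}

\begin{proof}
Since $[F:F^p]=p$, we have $n\leqslant p-1$. Let $v$ be the row vector $(v_0,\ldots,v_n)$. For a separating element $x\in F$, write $\partial_x=d/dx$, and let
\[ W_x=\det\bigl(v\circ\Phi,\ v,\ \partial_xv,\ \ldots,\ \partial_x^{\,n-1}v\bigr) \]
be the determinant with the indicated rows.

\smallskip
\textbf{Claim.} $W_x\neq0$.

The field of constants of $\partial_x$ is $F^p$. By the Wronskian criterion, the rows $v,\partial_xv,\ldots,\partial_x^{\,n}v$ are linearly independent over $F$. If $W_x=0$, then we can therefore write
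\[ v\circ\Phi=a_0v+a_1\partial_xv+\cdots+a_i\partial_x^{\,i}v \]
with $i\leqslant n-1$, $a_0,\ldots,a_i\in F$ and $a_i\neq0$. Apply $\partial_x$. The left side becomes zero, because its entries are $p$-th powers. The right side becomes $a_i\partial_x^{\,i+1}v$ plus a combination of $v,\ldots,\partial_x^{\,i}v$. This contradicts independence and proves the claim.

\smallskip
Set $c=n(n-1)/2$. The chain rule and row operations show that $W_x\,(dx)^c$ does not depend on $x$. Let
\[ R=\operatorname{div}\bigl(W_x\,(dx)^c\bigr)+\Phi^*A+nA . \]
Then $\deg R=(q+n)\deg A+n(n-1)(g-1)$. It suffices to show that $R$ is effective and has multiplicity at least $n$ at every point of $S$.

Let $y$ be a local parameter at a point $P\in Y$. Let $h$ and $h'$ be local equations of $A$ at $P$ and at $\Phi(P)$, respectively, and take $h'=h$ if $P\in S$. The Leibniz rule and row operations give
\begin{equation}\label{e:local}
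(h'\circ\Phi)\,h^n\,W_y=\det\bigl((h'v)\circ\Phi,\ hv,\ \partial_y(hv),\ \ldots,\ \partial_y^{\,n-1}(hv)\bigr).
\end{equation}
The order of the left side at $P$ is the multiplicity of $R$ at $P$. All entries on the right side are regular at $P$, so $R$ is effective.

Now suppose that $P\in S$. View $w=hv$ as a vector of power series in $y$, and let $z=y\circ\Phi\in y\,k[[y]]$. The first row in~\eqref{e:local} is $w(z)$. Since $n<p$, Taylor's formula gives
\[ w(z)\equiv\sum_{i=0}^{n-1}\frac{(z-y)^i}{i!}\,\partial_y^{\,i}w\pmod{y^n}. \]
Thus, modulo $y^n$, the first row is a combination of the other rows. Hence~\eqref{e:local} vanishes to order at least $n$ at $P$, as required.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sect:key}

Let $U=u_1\cdots u_m$ and $M=UN$. Choose the primitive $M$-th root of unity $\zeta_M$ defining $X(M)$ so that $\zeta_M^U=\zeta_N$. To distinguish the two levels, we write $s$ for the Tate parameter at level $M$, so that $F_M\subset k((s))$. We first recall the degeneracy maps from $X(M)$ to $X(N)$.

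\begin{lemma}\label{lem:degeneracy}
For each positive divisor $u$ of $U$, there is a morphism $\pi_u\colon X(M)\to X(N)$ of degree $\mu_M/\mu_N$ such that
\[ (f\circ\pi_u)(s)=f(s^{uU})\qquad\text{for all } f\in F_N . \]
\end{lemma}

\begin{proof}
Given a point $(E,P,Q)$ of $Y(M)$, let $\phi\colon E\to E'$ be the quotient by the cyclic subgroup of order $u$ generated by $(M/u)P$. Set
\[ \pi_u(E,P,Q)=\bigl(E',\ (U/u)\phi(P),\ U\phi(Q)\bigr). \]
Both points are killed by $N$, and
\[ e_N\bigl((U/u)\phi(P),\,U\phi(Q)\bigr)=e_M\bigl(\phi(P),\phi(Q)\bigr)^{U/u}=\zeta_M^{U}=\zeta_N . \]
So $\pi_u$ is a morphism $Y(M)\to Y(N)$, and it extends to $X(M)$.

For the Tate curve $\mathbb{G}_m/s^{M\Z}$ with basis $(\zeta_M,s)$, the isogeny $\phi$ is the $u$-th power map onto $\mathbb{G}_m/s^{uM\Z}$. The resulting basis is $(\zeta_N,s^{uU})$. This is the Tate curve of level $N$ with $t=s^{uU}$, which proves the formula for $f\circ\pi_u$.

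It remains to compute the degree. Isogenies preserve both supersingularity and potentially good reduction, so $\pi_u^{-1}(S_N)=S_M$. Moreover, $\pi_u$ is unramified on $Y(M)$. Indeed, $E$ is the quotient of $E'$ by the kernel of the dual isogeny, which is \'etale. So a first-order deformation of $(E,P,Q)$ that induces the trivial deformation of $E'$ is itself trivial. We conclude from~\eqref{e:mass} that $\deg\pi_u=|S_M|/|S_N|=\mu_M/\mu_N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $V'\subset F_M$ be the $k$-span of all products
\[ (f_1\circ\pi_{u_1})(f_2\circ\pi_{u_2})\cdots(f_m\circ\pi_{u_m}),\qquad f_1,\ldots,f_m\in V . \]
Then $V'\subset L(A)$, where $A=\pi_{u_1}^*B+\cdots+\pi_{u_m}^*B$. By Lemma~\ref{lem:degeneracy},
\begin{equation}\label{e:degA}
\deg A=m\,\frac{\mu_M}{\mu_N}\,\deg B .
\end{equation}

Each substitution $t\mapsto s^{u_iU}$ carries $k((t^p))$ into $k((s^p))$. Consequently, for any non-zero $w_1,\ldots,w_m\in\Lambda V$, the $k((s^p))$-span of $V'$ contains
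\[ w_1(s^{u_1U})\cdots w_m(s^{u_mU}). \]
This series has order $U\bigl(u_1\ord_tw_1+\cdots+u_m\ord_tw_m\bigr)$. Therefore
\[ \cE(V')\supset U\cdot(u_1\cE+\cdots+u_m\cE). \]
Since $U$ is prime to $p$, it follows that $|\cE(V')|\geqslant n+1$. By Lemma~\ref{lem:exponents} at level $M$, the space $V'$ contains $n+1$ functions that are linearly independent over $F_M^{\,p}$.

We apply Lemma~\ref{lem:SV} to these functions, with $Y=X(M)$, $S=S_M$, and $\Phi$ as in Lemma~\ref{lem:frob}. Using~\eqref{e:genus} and~\eqref{e:mass} at level $M$, we obtain
\[ n(p-1)\frac{\mu_M}{12}\leqslant(p^2+n)\deg A+n(n-1)\frac{\mu_M}{12}. \]
Equivalently, $(p^2+n)\deg A\geqslant n(p-n)\mu_M/12$. Substituting~\eqref{e:degA} and cancelling $\mu_M$ gives the proposition.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm:main}}\label{sect:conclusion}

Set $b=\lfloor\log_2p\rfloor$. Pulling a function back along a covering of modular curves multiplies its degree and the index by the same factor. It therefore suffices to prove the theorem for the curves $X_e=X(p^e;N)$, which have index $\mu(X_e)=\varphi(p^e)\mu_N$. We fix $N$ and argue by induction on $e$. Let $f$ be a non-constant function on $X_e$.

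\smallskip
\textbf{Case 1: $e=0$.} Extracting $p$-th roots lowers the degree, so we may assume that $f\notin F_N^{\,p}$. Let $B$ be the polar divisor of $f$, and let $V$ be the span of $1$ and $f$. By Lemma~\ref{lem:exponents}, $\cE=\cE(V)$ has the form $\{0,a\}$ with $a\neq0$. Take $m=b$ and $u_i=2^{i-1}$. These integers are prime to $p$; note that $b=1$ when $p=2$. By uniqueness of binary expansions and the inequality $2^b\leqslant p$, the set
\[ u_1\cE+\cdots+u_b\cE=\{0,\ a,\ 2a,\ \ldots,\ (2^b-1)a\} \]
has $2^b$ elements. Since $p<2^{b+1}$, we may take $n=\lfloor p/2\rfloor$ in Proposition~\ref{prop:key}. If $p$ is odd, then
\[ \frac{n(p-n)}{p^2+n}=\frac{p-1}{2(2p-1)}\geqslant\frac15 , \]
and if $p=2$, then the left side equals $1/5$. Hence $b\deg f\geqslant\mu_N/60$. This proves the theorem for level prime to $p$.

\smallskip
The Igusa structure is handled by the Castelnuovo--Severi inequality~\cite[Theorem~3.11.3]{Sti09}; compare Schweizer's results~\cite{Sch05} on the Igusa curves themselves. We use the inequality in the following form. If $Z\to Z_0$ is a covering of curves of degree $\delta>1$, and $k(Z)=k(Z_0)(f)$ for a function $f$ on $Z$, then
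\begin{equation}\label{e:CS}
2(\delta-1)\deg f\geqslant\bigl(2g(Z)-2\bigr)-\delta\bigl(2g(Z_0)-2\bigr).
\end{equation}
We also need two facts about Igusa curves; see~\cite[Chapter~12]{KM85}, in particular Corollary~12.9.4. The covering $X_e\to X_0=X(N)$ is Galois with group $(\Z/p^e\Z)^\times$ and is totally ramified over every point of $S_N$. For $e\geqslant1$, its genus is given by
\begin{equation}\label{e:igusa}
2g(X_e)-2=\varphi(p^e)\left(\frac{p^e\mu_N}{12}-\frac{\mu_N}{N}\right).
\end{equation}

If $e\geqslant1$ and $f$ comes from $X_{e-1}$, then the required bound follows from the induction hypothesis. So we assume from now on that $f\notin k(X_{e-1})$.

\smallskip
\textbf{Case 2: $e=1$.} Let $Z$ be the curve with function field $F_N(f)$, and let $\delta>1$ be its degree over $X(N)$. This covering is totally ramified over $S_N$. By the Riemann--Hurwitz formula, the right side of~\eqref{e:CS} is at least $(\delta-1)|S_N|$. So the degree of $f$ on $Z$, and a fortiori on $X_1$, is at least
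\[ \frac{|S_N|}{2}=\frac{(p-1)\mu_N}{24}=\frac{\mu(X_1)}{24}. \]

\smallskip
\textbf{Case 3: $e\geqslant2$.} The covering $X_e\to X_{e-1}$ has prime degree $p$, so $f$ generates the corresponding field extension. By~\eqref{e:CS} and~\eqref{e:igusa},
\[ 2(p-1)\deg f\geqslant\varphi(p^e)\,(p^e-p^{e-1})\,\frac{\mu_N}{12}. \]
Thus $\deg f\geqslant p^{e-1}\mu(X_e)/24$. In both of the last two cases the bound is stronger than required, and the proof is complete. \qed

\section{Proof of Theorem~\ref{thm:torsion}}\label{sect:torsion}

We follow Poonen's deduction~\cite{Poo07} of uniform boundedness from a gonality bound. Let $N\geqslant3$ be prime to $p$, let $e\geqslant0$, and let $G$ be the image of $\Gal(K^{\rm sep}/K)$ in $\cG(p^e;N)$. A choice of level structure on $E$ gives a $K^{\rm sep}$-point of $X(p^e;N)$ whose Galois conjugates lie in its $G$-orbit. We obtain a $K$-point of $X=X(p^e;N)/G$, that is, a morphism $C\to X$. This morphism is non-constant because $j(E)\notin k$.

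A curve dominated by $C$ has gonality at most $\gamma$; see~\cite[Proposition~A.1]{Poo07}. Theorem~\ref{thm:main} now gives
\begin{equation}\label{e:index}
[\cG(p^e;N):G]\leqslant60\,\gamma\log_2p .
\end{equation}

\smallskip
(a) By~\eqref{e:index}, the image of $\rho_E$ in $(\Z/p^e\Z)^\times\times\SL_2(\Z/N\Z)$ has index at most $120\,\gamma\log_2p$, for all $e$ and $N$. The image of $\rho_E$ is closed, so the same bound holds in the inverse limit.

\smallskip
(b) We may assume that $N\geqslant3$. Take $e=0$. The group $G$ stabilizes a cyclic subgroup of order $N$ in $(\Z/N\Z)^2$, so its index is at least $N\prod_{\ell\mid N}(1+\ell^{-1})\geqslant N$. Now apply~\eqref{e:index}.

\smallskip
(c) Again assume that $N\geqslant3$, and take $e=0$. The group $G$ fixes an element of order $N$ up to sign, so its index is at least
\[ \frac{N^2}{2}\prod_{\ell\mid N}(1-\ell^{-2})>\frac{3N^2}{\pi^2}. \]
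By~\eqref{e:index}, $N^2<20\pi^2\gamma\log_2p<225\,\gamma\log_2p$. \qed

\section{A variant of Theorem~\ref{thm:main} for linear series of higher dimension}\label{sect:series}

In Case~1 of Section~\ref{sect:conclusion} we needed about $\log_2 p$ factors, because a pencil has only two exponents. A larger linear series needs fewer factors. This leads to a bound which is independent of $p$ as soon as the dimension is at least a fixed power of $p$.

\begin{theorem}\label{thm:series}
Let $X$ be a modular curve over $k$ of level prime to $p$. If $B$ is a divisor on $X$ with $\dim L(B)=r+1\geqslant2$, then
\[ \deg B\geqslant\frac{\mu(X)}{1200}\,\min\left\{1,\ \frac{\log(r+1)}{\log p}\right\}. \]
\end{theorem}

We will use a standard averaging lemma from additive combinatorics; cf.~\cite[Lemma~2.1]{BKT04}.

\begin{lemma}\label{lem:sumset}
If $T$ and $\cE$ are non-empty subsets of $\F_p$, then there is $u\in\F_p^\times$ with $|T+u\cE|\geqslant\frac12\min\{|T||\cE|,\ p-1\}$.
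\end{lemma}

\begin{proof}
Let $\sigma=|T||\cE|$. For $u\in\F_p^\times$, let $R(u)$ be the number of solutions of $a+ux=a'+ux'$ with $a,a'\in T$ and $x,x'\in\cE$. Exactly $\sigma$ of these have $x=x'$, and a quadruple with $x\neq x'$ is a solution for at most one $u$. So some $u$ satisfies $R(u)\leqslant\sigma+\sigma^2/(p-1)$. By the Cauchy--Schwarz inequality,
\[ |T+u\cE|\geqslant\frac{\sigma^2}{R(u)}\geqslant\left(\frac1\sigma+\frac1{p-1}\right)^{-1}, \]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
After pulling back, we may assume that $X=X(N)$. Write $\mu=\mu_N$, $d=\deg B$, $V=L(B)$ and $b=\lfloor\log_2p\rfloor$. A non-constant ratio of two elements of $V$ has degree at most $d$, so $d\geqslant\mu/(60b)$ by Theorem~\ref{thm:main}. This already implies the assertion if $b\leqslant19$ or $r\leqslant2$. The assertion is also clear if $d>\mu/12$. Assume from now on that $b\geqslant20$, $r\geqslant3$ and $d\leqslant\mu/12$. Let $\cE=\cE(V)$ and $\nu=|\cE|$.

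\smallskip
\textbf{Claim.} $\nu\geqslant\min\{r+1,\ p^{1/3}\}$.

Suppose that $\nu\leqslant r$. By Lemma~\ref{lem:exponents}, we can choose $v_1,\ldots,v_\nu\in V$ forming a basis of the $F_N^{\,p}$-span of $V$. Choose $v\in V$ outside their $k$-span. Then
\[ v=h_1^pv_1+\cdots+h_\nu^pv_\nu \]
with $h_1,\ldots,h_\nu\in F_N$, and some $h_i$ is non-constant. Differentiate this equation $\nu-1$ times with respect to a separating element $x$. By Cramer's rule, $h_i^p$ is a ratio of two Wronskians, each formed from $\nu$ elements of $L(B)$. The local computation in the proof of Lemma~\ref{lem:SV}, with the first row omitted, shows that both Wronskians lie in $L\bigl(\nu B+\binom{\nu}{2}\operatorname{div}(dx)\bigr)$. Hence, by Theorem~\ref{thm:main} and~\eqref{e:genus},
\[ \frac{p\,\mu}{60b}\leqslant p\deg h_i\leqslant\nu d+\nu(\nu-1)(g_N-1)\leqslant\frac{\nu^2\mu}{12}. \]
Since $b\geqslant20$, we have $5b\leqslant2^{b/3}\leqslant p^{1/3}$. Thus $\nu^2\geqslant p/(5b)\geqslant p^{2/3}$, which proves the claim.

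\smallskip
In particular, $4\leqslant\nu\leqslant p$. Let
\[ m=\left\lceil\frac{2\log p}{\log\nu}\right\rceil\leqslant\frac{3\log p}{\log\nu}. \]
Applying Lemma~\ref{lem:sumset} $m$ times, starting from $T=\{0\}$, we find positive integers $u_1,\ldots,u_m$ prime to $p$ with
\[ |u_1\cE+\cdots+u_m\cE|\geqslant\min\left\{\left(\frac\nu2\right)^m,\ \frac{p-1}2\right\}=\frac{p-1}{2}. \]
The last equality holds because $(\nu/2)^m\geqslant\nu^{m/2}\geqslant p$. We may therefore take $n=(p-3)/2$ in Proposition~\ref{prop:key}. For this $n$,
\[ \frac{n(p-n)}{p^2+n}=\frac{p^2-9}{4p^2+2p-6}\geqslant\frac15 , \]
so $md\geqslant\mu/60$. Together with the claim, this gives
\[ d\geqslant\frac{\mu}{180}\cdot\frac{\log\nu}{\log p}\geqslant\frac{\mu}{540}\,\min\left\{1,\ \frac{\log(r+1)}{\log p}\right\}. \qedhere \]
\end{proof}

\end{document}
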